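\documentclass[11pt,a4paper]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathpazo}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Hyp}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pone}{\mathbb P^1}
\newcommand{\M}{\mathcal M}
\newcommand{\Net}{\mathcal N}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\arcsinh}{\operatorname{arcsinh}}

\title{Chromatic numbers of typical hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\em Abstract.}
The $d$-chromatic number of a surface is the least number of colors for which no two points at distance $d$ need share a color. Parlier and Petit constructed hyperbolic surfaces on which it is exponential in $d$, and closed surfaces of genus $g$ on which it is at least of order $\sqrt g$. We prove that this behavior is exceptional. On every complete hyperbolic surface, the $d$-chromatic number is at most quadratic in $d$ for all but countably many $d$. On almost every closed surface it is polynomially bounded for all $d$, uniformly in the genus. Consequently the chromatic number of a random surface of genus $g$ is at most a power of $\log g$. Measurable colorings of the same random surface need a power of $g$ colors. Thus the equality of ordinary and measurable chromatic numbers, recently found in Euclidean space, fails for hyperbolic surfaces.

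\section{Introduction}

A $d$-coloring of a metric space $X$ is a coloring of its points in which points at distance exactly $d$ never have the same color. The least possible number of colors is the $d$-chromatic number $\chi(X,d)$, and the chromatic number of $X$ is $\chi(X)=\sup_{d>0}\chi(X,d)$. If $X$ is a Riemannian manifold and the color classes are required to be measurable, one obtains numbers $\chi_m(X,d)$ and $\chi_m(X)$. Determining $\chi(\R^2)$ is the Hadwiger--Nelson problem. Sz\'ekely \cite{Sze} conjectured that ordinary and measurable chromatic numbers of Euclidean spaces can differ. The recent preprints \cite{OpenAI,Dav,KKV} show that they do not, and a transfer to measurable colorings is the first step in the proof that $\chi(\R^2)\geq 6$ \cite{OpenAI}.

For the hyperbolic plane $\Hyp$, the number $\chi(\Hyp,d)$ grows at most linearly in $d$ \cite{Klo,PP2}. Other hyperbolic surfaces can need many more colors. Parlier and Petit \cite{PP} proved that $\chi(S,d)\leq Ce^d$ for every complete hyperbolic surface $S$, and that $\chi(S)\leq Cg$ if $S$ is closed of genus $g$. They also built, for every $d$, a surface with $\chi(S,d)\geq ce^{d/2}$, and for every $g$ a closed surface with $\chi(S)\geq c\sqrt g$. Golubev \cite{Gol} then showed that for measurable colorings no special construction is needed: every closed surface of systole at least $2d$ has $\chi_m(S,d)\geq e^{d/2}/(1+d)$.

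Together with the Euclidean results, this suggests that exponential growth should be the rule. Our first result says that it is the exception. Throughout, surfaces are connected and orientable. A surface $S=\Gamma\backslash\Hyp$ is {\it defined over} a field $K\subset\R$ if $\Gamma$ can be chosen inside $\PGL_2(K)$. As $\Gamma$ is countable, every surface is defined over a countable field.

\begin{theorem}\label{thm:A}
There is a constant $C_1$ such that every complete hyperbolic surface $S$ satisfies
$$
\chi(S,d)\leq C_1(1+d)^2
$$
for all but countably many $d>0$. More precisely, if $S$ is defined over $K$, the bound holds whenever $e^d$ is transcendental over $K$.
\end{theorem}

There is no assumption on the topology, the area or the injectivity radius. The examples of \cite{PP} show that the exceptional distances cannot be dispensed with. By Lindemann's theorem, the bound applies at every integer distance on every surface defined over a number field, and in particular on every arithmetic surface. Comparison with Golubev's bound gives an exponential gap.

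\begin{corollary}\label{cor:gap}
For every $d>0$ such that $e^d$ is transcendental, for instance every positive integer, there is a closed arithmetic surface $S$ with
$$
\chi(S,d)\leq C_1(1+d)^2\qquad\text{and}\qquad \chi_m(S,d)\geq \frac{e^{d/2}}{1+d}.
$$
\end{corollary}

Theorem \ref{thm:A} gives no information on $\chi(S)$, because the supremum over $d$ includes the exceptional distances. Our second result is that on almost every closed surface all distances obey a polynomial bound. Let $\M_g$ be the moduli space of closed hyperbolic surfaces of genus $g$, with the Weil--Petersson probability measure.

\begin{theorem}\label{thm:B}
There is a constant $C_2$ such that, for every $g\geq2$, almost every $S\in\M_g$ satisfies
$$
\chi(S,d)\leq C_2(1+d)^{75}\qquad\text{for all }d>0.
$$
\end{theorem}

We have not tried to optimize the exponent. Random surfaces have logarithmic diameter, so for them the linear bound in the genus is replaced by a polylogarithmic one.

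\begin{corollary}\label{cor:random}
There is a constant $C_3$ such that, with probability tending to $1$ as $g\to\infty$, a random surface $S\in\M_g$ satisfies
$$
\chi(S)\leq C_3(\log g)^{75}\qquad\text{and}\qquad\chi_m(S)\geq g^{1/13}.
$$
\end{corollary}

Parlier and Petit asked for the growth exponents of the {\it largest} values of $\chi(S,d)$ and $\chi(S)$. We do not determine those exponents. We show that large values can only come from algebraic coincidences, and Theorem \ref{thm:defect} below gives a lower bound on how many are needed.

The idea behind Theorem \ref{thm:A} is as follows. For two points $z,w$ of the upper half plane, being at distance $d$ is a condition on the cross ratio of $z,\bar z,w,\bar w$. If $e^d$ is transcendental over $K$, there is a place of the field $\C$ which leaves $\Gamma$ unchanged and sends this cross ratio to $0$. It must identify $z$ with $w$ or $\bar z$ with $\bar w$. This splits the distance graph of $S$ into two graphs, each of which lifts to a disjoint union of planes and cylinders. For Theorem \ref{thm:B} we keep $d$ fixed and use a valuation to degenerate the surface to a tree.

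Valuations were used to split the edges of flexible frameworks into two classes by Grasegger, Legersk\'y and Schicho \cite{GLS}. A version with cross ratios, on the sphere, is in \cite{GGLS}, and a periodic Euclidean version is in \cite{Dew}. Lemma \ref{lem:place} is a hyperbolic relative of these arguments. Reduction modulo a prime is also the classical way to color the points of the Euclidean plane with coordinates in a number field \cite{Woo,Mad}. The passage from a valuation to an action on a tree follows Culler and Shalen \cite{CS}. Results in a similar spirit, showing that typical norms on $\R^n$ have small chromatic number, were proved by different methods in \cite{ABS,ABD}.

Section \ref{s:prelim} collects notation and some elementary geometry. Section \ref{s:distance} proves Theorem \ref{thm:A} and Corollary \ref{cor:gap}. Section \ref{s:surface} proves Theorem \ref{thm:B} and Corollary \ref{cor:random}.

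\section{Preliminaries}\label{s:prelim}

\subsection{Chromatic numbers}

We write $S=\Gamma\backslash\Hyp$, where $\Hyp$ is the upper half plane and $\Gamma<\mathrm{PSL}_2(\R)$ is discrete and torsion free. For $x,y\in\Hyp$, we write $d_S(x,y)$ for the distance between their images in $S$. We call $(x,y)$ a {\it $d$-pair} if
$$
d_\Hyp(x,y)=d_S(x,y)=d.
$$
Subsets $X\subset S$ carry the metric $d_S$, and $\tilde X$ is the preimage of $X$ in $\Hyp$. A $d$-coloring of $X$ is the same thing as a $\Gamma$-invariant coloring of $\tilde X$ with no monochromatic $d$-pair.

The letter $C$ denotes absolute constants whose value may change from line to line. We use the axiom of choice freely. By the bound $\chi(S,d)\leq Ce^d$ of \cite[Theorem 1.1]{PP}, it suffices to prove our upper bounds for $d\geq2$, and we assume this in their proofs.

We will use the fact that a directed graph without loops and with out-degrees at most $D$ can be properly colored with $2D+1$ colors. Indeed, each of its finite subgraphs has a vertex of degree at most $2D$. So finite subgraphs can be colored by induction, and the de Bruijn--Erd\H os theorem \cite{dBE} applies.

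\subsection{Nets, balls and rays}

If $z,w\in\Hyp$ are at distance $\rho$, then \cite[Theorem 7.2.1]{Bea}
\begin{equation}\label{eq:dist}
\sinh\frac\rho2=\frac{|z-w|}{2\sqrt{\im z\,\im w}},
\qquad
\tanh^2\frac\rho2=\frac{(z-w)(\bar z-\bar w)}{(z-\bar w)(\bar z-w)}.
\end{equation}
Throughout the paper we set $\tau=\tanh(d/2)$. Note that $\Q(\tau)=\Q(e^d)$.

A {\it net} in a surface is a maximal set of points at mutual distances at least $1/10$. Every point of the surface is within $1/10$ of the net.

\begin{lemma}\label{lem:net}
At most $C(1+\ell)$ points of a net lie within distance $3$ of a given path of length $\ell$. At most $Ce^R$ lie in a given ball of radius $R$.
\end{lemma}

\begin{proof}
Lift the path to $\Hyp$, and lift each of the points in question to a point within distance $3$ of it. The open disks of radius $1/20$ around these lifts are disjoint, and they lie in a region of area at most $C(1+\ell)$. The same argument applies to a ball.
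\end{proof}

\begin{lemma}\label{lem:ball}
There is an integer $N_0$ such that, for $d\geq2$, every closed ball of radius $d/2+4$ in a hyperbolic surface can be partitioned into at most $N_0$ sets of diameter less than $d$.
\end{lemma}

\begin{proof}
It suffices to cover a ball in $\Hyp$ by such sets. Use polar coordinates. Divide the range of radii into $5$ intervals of length at most $d/2$, and the range of angles into intervals of length at most $e^{-4}$. Consider two points of the same piece, with radii $\rho,\rho'$ and angular difference $\theta$. The hyperbolic cosine of their distance is
$$
\cosh(\rho-\rho')+2\sinh\rho\,\sinh\rho'\,\sin^2\frac\theta2
\;\leq\; e^{d/2}+\frac{e^d}8\;<\;\frac{e^d}2\;<\;\cosh d.\qedhere
$$
\end{proof}

Given $\xi\in\partial\Hyp$ and $x\in\Hyp$, we write $x^\xi_t$ for the point at distance $t$ from $x$ on the ray from $x$ to $\xi$.

\begin{lemma}\label{lem:rays}
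Let $x,y\in\Hyp$ and $\xi\in\partial\Hyp$. There are a point $q\in[x,y]$ and numbers $0\leq s\leq d_\Hyp(x,q)$ and $0\leq s'\leq d_\Hyp(y,q)$ such that
$$
d_\Hyp(x^\xi_s,q)\leq1\qquad\text{and}\qquad d_\Hyp(x^\xi_{s+t},y^\xi_{s'+t})\leq2\quad\text{for all }t\geq0.
$$
\end{lemma}

\begin{proof}
Put $\xi$ at $\infty$. Let $q$ be the highest point of $[x,y]$, and choose $s,s'$ so that $x^\xi_s$ and $y^\xi_{s'}$ have the same height as $q$. The bounds on $s,s'$ hold because $\log\im z$ is $1$-Lipschitz.

If $[x,y]$ lies on a Euclidean half circle of radius $R$, with $q$ at angle $\theta$, then descending from $q$ changes the real part by at most $R(1-|\cos\theta|)\leq R\sin\theta=\im q$. If $[x,y]$ is vertical, the real part does not change. So $x^\xi_s$ and $y^\xi_{s'}$ are joined to $q$ by horizontal segments of hyperbolic length at most $1$. These segments get shorter when they are moved upwards.
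\end{proof}

\section{Bounding the chromatic number for almost every distance}\label{s:distance}

In this section we prove Theorem \ref{thm:A}, and then compare it with the lower bound for measurable colorings.

\subsection{Upper bounds}

We first treat planes and cylinders. For the plane the following bound is due to Kloeckner \cite{Klo}, see also \cite{PP2}. We need it for all cylinders, with a uniform constant. As in the colorings of trees in \cite{PP2,BEHJ}, a point is colored according to its ancestor at distance about $d/2$.

\begin{lemma}\label{lem:cyl}
Let $Y=H\backslash\Hyp$ be a hyperbolic surface such that $H$ fixes a point of $\partial\Hyp$. Then $\chi(Y,d)\leq Cd$ for $d\geq2$.
\end{lemma}

\begin{proof}
Put the fixed point at $\infty$, so that the elements of $H$ have the form $z\mapsto az+b$ with $a>0$. For $t\geq0$ the map $\phi_t(u+iv)=u+ie^tv$ is $1$-Lipschitz and commutes with $H$, so it descends to $Y$. Set $t_0=\log\sinh(d/2)>0$. Fix a net $\Net$ in $Y$, and for $x\in Y$ let $\nu(x)\in\Net$ be a point within $1/10$ of $\phi_{t_0}(x)$.

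For distinct $p,p'\in\Net$, draw an arrow from $p$ to $p'$ if $p'$ lies within distance $3$ of the path $\{\phi_t(p):0\leq t\leq d\}$. By Lemma \ref{lem:net} the out-degrees are at most $Cd$, so this graph can be colored with $Cd$ colors. It remains to show that $\nu(x)$ and $\nu(y)$ are adjacent whenever $d_Y(x,y)=d$.

Let $z,w$ be any lifts of $x,y$. We have $d_\Hyp(z,w)\geq d$ and $|\phi_{t_0}(z)-\phi_{t_0}(w)|\geq|z-w|$, so \eqref{eq:dist} gives
$$
\sinh\frac{d_\Hyp(\phi_{t_0}(z),\phi_{t_0}(w))}2\;\geq\; e^{-t_0}\sinh\frac d2=1.
$$
Hence $d_Y(\phi_{t_0}(x),\phi_{t_0}(y))>1$, and $\nu(x)\neq\nu(y)$.

Now take lifts $z=u+iv$ and $w=u'+iv'$ at distance exactly $d$. By symmetry we may assume $v\leq v'$, and then $t=\log(v'/v)$ lies in $[0,d]$. The points $\phi_{t_0+t}(z)$ and $\phi_{t_0}(w)$ both have height $e^{t_0}v'$. By \eqref{eq:dist},
$$
|u-u'|\leq|z-w|=2e^{t_0}\sqrt{vv'}\leq2e^{t_0}v',
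$$
so they are at distance at most $2$. Thus $\nu(y)$ is within distance $3$ of $\phi_t(\nu(x))$.
\end{proof}

The next lemma is the only place in this section where transcendence is used.

\begin{lemma}\label{lem:place}
Suppose that $e^d$ is transcendental over a field $K\subset\R$. There is a map $\zeta:\Pone(\C)\to\Pone(\C)$, commuting with the action of $\PGL_2(K)$, such that any $z,w\in\Hyp$ at distance $d$ satisfy
$$
\zeta(z)=\zeta(w)\qquad\text{or}\qquad\zeta(\bar z)=\zeta(\bar w).
$$
\end{lemma}

\begin{proof}
As $\tau$ is transcendental over $K$, there is a ring homomorphism $K[\tau]\to\C$ which is the identity on $K$ and sends $\tau$ to $0$. By Chevalley's extension theorem \cite[Theorem 5.21]{AM}, it extends to a homomorphism $\varphi:\mathcal O\to\C$ defined on a valuation ring $\mathcal O$ of $\C$. This means that $z\in\mathcal O$ or $1/z\in\mathcal O$ for every nonzero $z\in\C$.

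Every $z\in\Pone(\C)$ is therefore represented by a vector $\mathbf v_z\in\mathcal O^2$ with at least one coordinate a unit of $\mathcal O$. This vector is unique up to multiplication by a unit. Let $\zeta(z)$ be the point represented by the nonzero vector $\varphi(\mathbf v_z)$. A matrix in $\mathrm{GL}_2(K)$ lies in $\mathrm{GL}_2(\mathcal O)$, so it preserves the set of such vectors. It is also fixed by $\varphi$. Hence it commutes with $\zeta$.

If $z,w$ are at distance $d$, the second formula in \eqref{eq:dist} reads
$$
\det(\mathbf v_z,\mathbf v_w)\det(\mathbf v_{\bar z},\mathbf v_{\bar w})
=\tau^2\det(\mathbf v_z,\mathbf v_{\bar w})\det(\mathbf v_{\bar z},\mathbf v_w).
$$
All four determinants lie in $\mathcal O$, and $\varphi$ sends the right side to $0$. So it sends one of the two factors on the left to $0$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
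Let $\Gamma<\PGL_2(K)$, and let $e^d$ be transcendental over $K$. When $K$ is countable, this excludes only countably many $d$.

Choose one point $\eta$ in each $\Gamma$-orbit in $\Pone(\C)$, and let $\Gamma_\eta$ be its stabilizer. If $\eta\notin\partial\Hyp$, then $\Gamma_\eta$ fixes both $\eta$ and $\bar\eta$, one of which lies in $\Hyp$, so $\Gamma_\eta$ is trivial. In all cases $\Gamma_\eta$ fixes a point of $\partial\Hyp$. By Lemma \ref{lem:cyl}, the surface $\Gamma_\eta\backslash\Hyp$ has a $d$-coloring $f_\eta$ with values in $\{1,\dots,n\}$, where $n\leq Cd$ does not depend on $\eta$. We regard $f_\eta$ as a $\Gamma_\eta$-invariant function on $\Hyp$. The formula
$$
f(z,\gamma\eta)=f_\eta(\gamma^{-1}z),\qquad\gamma\in\Gamma,
$$
defines a $\Gamma$-invariant function on $\Hyp\times\Pone(\C)$.

The two points of a $d$-pair are at distance $d$ in every intermediate cover of $S$. Hence $f(z,\omega)\neq f(w,\omega)$ for every $d$-pair $(z,w)$ and every $\omega\in\Pone(\C)$. Now color $z\in\Hyp$ by
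$$
\bigl(f(z,\zeta(z)),\,f(z,\zeta(\bar z))\bigr)\in\{1,\dots,n\}^2.
$$
This coloring is $\Gamma$-invariant, because $\Gamma$ commutes with $\zeta$ and with complex conjugation. By Lemma \ref{lem:place}, the colors of the two points of a $d$-pair differ in at least one coordinate. So $\chi(S,d)\leq n^2$.
\end{proof}

\subsection{Lower bounds for measurable colorings}

The following is Golubev's bound, with an error term that we will need for random surfaces.

\begin{lemma}\label{lem:meas}
Let $S$ be closed and let $d>0$. Let $\beta$ be the proportion of the area of $S$ on which the injectivity radius is less than $d$. Then
$$
\frac1{\chi_m(S,d)}\leq\beta+(1+d)e^{-d/2}.
$$
\end{lemma}

\begin{proof}
Let $\mu$ be the area, normalized to have total mass $1$. Let $A$ be the operator on $L^2(S,\mu)$ that averages a function over the endpoints of the geodesics of length $d$ issuing from a point. It is self-adjoint and fixes the constants. By \cite[Section 3]{Gol}, its spectrum is bounded below by $-\lambda$, where $\lambda=(1+d)e^{-d/2}$.

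Let $I_1,\dots,I_n$ be the classes of a measurable $d$-coloring. The function $A\mathbf 1_{I_j}$ vanishes at the points of $I_j$ where the injectivity radius is at least $d$. Therefore
$$
\beta\geq\sum_j\langle A\mathbf 1_{I_j},\mathbf 1_{I_j}\rangle\geq\sum_j\bigl(\mu(I_j)^2-\lambda\mu(I_j)\bigr)\geq\frac1n-\lambda.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
Take any closed arithmetic surface. It is defined over a number field $K$. Its fundamental group is residually finite, so it has a finite cover $S$ of systole at least $2d$, and $S$ is also defined over $K$. Apply Theorem \ref{thm:A}, and Lemma \ref{lem:meas} with $\beta=0$.
\end{proof}

\section{Bounding the chromatic number for almost every surface}\label{s:surface}

We prove Theorem \ref{thm:B} in a form that applies to all closed surfaces. For $S\in\M_g$, consider the numbers $\cosh\ell$, where $\ell$ runs over the lengths of the closed geodesics of $S$. Let $\delta(S)$ be the least integer $\delta\geq0$ such that $6g-6-\delta$ of these numbers are algebraically independent over $\Q$.

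\begin{theorem}\label{thm:defect}
Every closed hyperbolic surface $S$ satisfies
$$
\chi(S,d)\leq C(1+d)^{75}+C\,\delta(S)\,(1+d)\qquad\text{for all }d>0.
$$
\end{theorem}

The proof has four steps. We first extend Lemma \ref{lem:cyl} to a setting where each point carries a list of points at infinity. We then remove a part of $S$ that is cheap to color, so that what remains is carried by a free group with algebraically independent generators. A valuation gives a map from $\Pone(\C)$ to a tree on which this group acts. Finally we read off the lists from the tree.

\subsection{Coloring with lists of points at infinity}

\begin{proposition}\label{prop:lists}
Let $d\geq2$, let $k,\Delta\geq1$ be integers, and let $X\subset S$. Suppose that sets $M(x)\subset L(x)\subset\partial\Hyp$ are assigned $\Gamma$-equivariantly to the points $x\in\tilde X$, with $|M(x)|\leq k$ and $|L(x)|\leq\Delta$. Suppose also that every $d$-pair $(x,y)$ in $\tilde X$ satisfies
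$$
M(x)\cap L(y)\neq\emptyset\qquad\text{or}\qquad M(y)\cap L(x)\neq\emptyset.
$$
Then $\chi(X,d)\leq(C\Delta d^2)^{2k+1}$.
\end{proposition}

\begin{proof}
Fix a net $\Net\subset S$ and a nearest point map $S\to\Net$. Let $\nu:\Hyp\to\Net$ be its composition with the projection.

\smallskip
{\it Functions attached to the net.}
Set $n=N_0+\lceil d\rceil+1$. For $p\in\Net$ define $f_p:S\to\{1,\dots,n\}$ as follows. On the closed ball of radius $d/2+4$ around $p$, use the first $N_0$ values to number the pieces given by Lemma \ref{lem:ball}. Outside this ball, use the other values to record $\lfloor d_S(p,\cdot)\rfloor$ modulo $\lceil d\rceil+1$. If $d_S(x,y)=d$, then $f_p(x)\neq f_p(y)$ as soon as
\begin{equation}\label{eq:separate}
d_S(p,x)\leq d/2+4\qquad\text{or}\qquad d_S(p,x)\geq d_S(p,y)+1.
\end{equation}

{\it Lists of net points.}
For $x\in\tilde X$ and $\xi\in M(x)$, let $t^*=t^*(x,\xi)$ be the largest $t\in[0,d]$ with $d_S(x,x^\xi_t)\geq t-1$. Put
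$$
M'(x)=\bigl\{\nu(x^\xi_{d/2+3}),\ \nu(x^\xi_{t^*})\ :\ \xi\in M(x)\bigr\}.
$$
Let $L'(x)$ be the set of net points within distance $3$ of the projection of one of the segments $[x,x^\xi_{3d}]$, $\xi\in L(x)$. These sets depend only on the image of $x$ in $X$. We have $M'(x)\subset L'(x)$ and $|M'(x)|\leq2k$. By Lemma \ref{lem:net}, $|L'(x)|\leq D$ for some integer $D$ with $2\leq D\leq C\Delta d$. All points of $L'(x)$ are within distance $5d$ of $x$.

Let $(x,y)$ be a $d$-pair with $\xi\in M(x)\cap L(y)$. We claim that
\begin{equation}\label{eq:claim}
f_p(x)\neq f_p(y)\quad\text{for some }p\in M'(x)\cap L'(y).
\end{equation}
Take $q,s,s'$ from Lemma \ref{lem:rays} and put $r=d_\Hyp(x,q)$. Then $r-1\leq s\leq r$ and $s'\leq d-r$. For $s\leq t\leq2d$, the point $x^\xi_t$ is within distance $2$ of $y^\xi_{t-s+s'}$, and $t-s+s'\leq3d$. So $\nu(x^\xi_t)\in L'(y)$ for these $t$.

If $r\leq d/2+3$, take $p=\nu(x^\xi_{d/2+3})$. It lies in $L'(y)$ and satisfies the first condition in \eqref{eq:separate}.

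Suppose that $r>d/2+3$. As $[x,y]$ projects to a shortest path, $d_S(x,q)=r$. Thus $d_S(x,x^\xi_s)\geq r-1\geq s-1$, and so $s\leq t^*\leq d$. We have $d_S(x,x^\xi_{t^*})\geq t^*-1$, while
$$
d_S(y,x^\xi_{t^*})\leq t^*-s+s'+2\leq t^*+3-(2r-d)<t^*-3.
$$
Hence $p=\nu(x^\xi_{t^*})$ lies in $L'(y)$ and satisfies the second condition in \eqref{eq:separate}. This proves \eqref{eq:claim}.

\smallskip
{\it Random color classes.}
This step is a variant of Linial's color reduction \cite{Lin}. By Lemma \ref{lem:net}, we can greedily label the net by a map $\kappa:\Net\to\{1,\dots,N\}$, with $N\leq Ce^{10d}$, so that distinct points at distance at most $10d$ have distinct labels. In particular $\kappa$ is injective on each $L'(x)$.

Given $\psi:\{1,\dots,N\}\to\{0,1,\dots,n\}$, let $I_\psi$ be the set of $x\in X$ such that
$$
\psi(\kappa(p))=f_p(x)\ \text{ for all }p\in M'(x),\qquad
\psi(\kappa(p))\in\{0,f_p(x)\}\ \text{ for all }p\in L'(x).
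$$
By \eqref{eq:claim}, $I_\psi$ contains no two points at distance $d$.

Choose the values of $\psi$ independently, giving probability $1-1/D$ to $0$ and probability $1/(nD)$ to each other value. A given $x\in X$ lies in $I_\psi$ with probability at least
$$
(nD)^{-2k}(1-1/D)^D\geq\tfrac14(nD)^{-2k}.
$$
This event depends only on the {\it type} of $x$, by which we mean the set of pairs $(\kappa(p),f_p(x))$ for $p\in L'(x)$, with those coming from $M'(x)$ marked. The number of types is at most $(2nN+1)^D\leq e^{CdD}$.

Take $m$ independent copies of $\psi$. The probability that the sets $I_\psi$ fail to cover $X$ is at most $\exp\bigl(CdD-\frac m4(nD)^{-2k}\bigr)$. This is less than $1$ for some $m\leq(CdD)^{2k+1}$, and the proposition follows.
\end{proof}

\subsection{Cutting the surface}\label{ss:cut}

From now on $S$ is closed of genus $g$, $d\geq2$, and $\Net$ is a net in $S$. The Delaunay decomposition of $\Hyp$ with vertex set $\tilde\Net$ consists of compact convex polygons, which $\Gamma$ permutes freely. Adding diagonals equivariantly gives a triangulation of $\Hyp$. It descends to a triangulation of $S$, possibly with loops and multiple edges. The constant in the next lemma does not depend on the systole.

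\begin{lemma}\label{lem:path}
Suppose that a segment $[x,y]\subset\Hyp$ of length $\ell$ projects to a shortest path in $S$. Let $v_x,v_y$ be points of $\tilde\Net$ nearest to $x,y$. Then $v_x$ and $v_y$ are joined by an edge path with at most $C(1+\ell)$ vertices, all within distance $1/10$ of $[x,y]$.
\end{lemma}

\begin{proof}
Let $V$ be the set of points of $\tilde\Net$ whose closed Voronoi cells meet $[x,y]$. They are all within $1/10$ of $[x,y]$. The points of $\tilde\Net$ nearest to a given point of $\Hyp$ form a vertex, an edge or the vertex set of a polygon of the Delaunay decomposition. It follows that $V$ spans a connected subgraph. By Lemma \ref{lem:net}, $V$ meets at most $C(1+\ell)$ orbits of $\Gamma$. We show that it contains at most three points of each.

Fix $v\in V$, and suppose that the cells of $v$ and $\gamma v$ meet $[x,y]$ at $z$ and $z'$. Then $d_\Hyp(z,z')=d_S(z,z')\leq1/5$, so $\gamma$ moves $v$ by at most $2/5$. Elements of $\Gamma$ that move the same point by less than $2\arcsinh(1)$ lie in a common cyclic subgroup \cite[Theorem 8.3.1]{Bea}. So all these $\gamma$ are powers $\gamma_0^j$ of one hyperbolic element $\gamma_0$, of translation length $\ell_0$ say.

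Let $u:\Hyp\to\R$ be the orthogonal projection to the axis of $\gamma_0$, parametrized by arc length so that $u\circ\gamma_0=u+\ell_0$. For fixed signed distances to the axis, the distance between two points is a strictly increasing function of the absolute difference of their $u$-coordinates. Each of the pairs $(v,z)$, $(z,z')$ and $(z',\gamma_0^jv)$ realizes the distance in $S$. So within each pair the $u$-coordinates differ by at most $\ell_0/2$. Thus $|j|\ell_0\leq3\ell_0/2$, and $|j|\leq1$.
\end{proof}

\noindent{\it A free subgroup.}
We use a tree--cotree decomposition \cite{Epp}. Choose a root in $\Net$ and a breadth-first spanning tree $P$ of the $1$-skeleton of the triangulation of $S$. Paths in $P$ starting at the root are then shortest edge paths.

Let $G\subset S$ be the graph with one vertex in each triangle and one edge across each edge not in $P$. Its degrees are at most $3$. It is a deformation retract of $S\setminus P$, which is homeomorphic to $S$ minus a point. So $G$ is connected, and $\pi_1(G)$ is free of rank $2g$ and maps onto $\Gamma$.

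Choose a spanning tree of $G$ and a lift $G_0\subset\Hyp$ of it. Orient the remaining edges $e_1,\dots,e_{2g}$ of $G$. Let $e_i^+$ be the lift of $e_i$ that starts in $G_0$. It ends in $\gamma_iG_0$ for some $\gamma_i\in\Gamma$, and $e_i^-=\gamma_i^{-1}e_i^+$ ends in $G_0$. The elements $\gamma_1,\dots,\gamma_{2g}$ generate $\Gamma$. After conjugating $\Gamma$, we may assume that no $\gamma_i$ sends $0$ to $\infty$, and write
$$
\gamma_i=\begin{pmatrix}a_i&b_i\\c_i&1\end{pmatrix}\in\PGL_2(\R).
$$

A matrix of translation length $\ell$ has $\mathrm{tr}^2/\det=2+2\cosh\ell$. Hence the field generated by the $6g$ numbers $a_i,b_i,c_i$ has transcendence degree at least $6g-6-\delta(S)$ over $\Q$. So at least $6g-7-\delta(S)$ of these numbers are algebraically independent over $\Q(\tau)$. We discard the indices of the others and obtain a set $J\subset\{1,\dots,2g\}$, with $|J|\leq\delta(S)+7$, such that
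\begin{equation}\label{eq:indep}
\text{the numbers }a_i,b_i,c_i\ (i\notin J)\text{ are algebraically independent over }\Q(\tau).
\end{equation}

A relation among the $\gamma_i$ with $i\notin J$ would hold identically on $\PGL_2(\C)$, which contains free groups of every finite rank. So these elements freely generate a free subgroup $\Lambda<\Gamma$, possibly trivial. In particular $J\neq\emptyset$.

Delete from $G$ the edges $e_i$ with $i\in J$, and let $\F\subset\Hyp$ be the preimage of the resulting connected graph. The fundamental group of that graph injects into $\Gamma$, so $\F$ is a forest. Let $T$ be its component containing $G_0$. The stabilizer of $T$ is $\Lambda$, and all components are translates of $T$.

\medskip
\noindent{\it The part to be removed.}
For each $i\in J$, take the edge of the triangulation crossed by $e_i$, and the two paths in $P$ from the root to its endpoints. Let $Q\subset\Net$ be the set of vertices on these $2|J|$ paths, and let
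$$
X=\{x\in S:\ d_S(x,Q)>d/2+1\}.
$$

\begin{lemma}\label{lem:removed}
We have $\chi(S\setminus X,d)\leq C(\delta(S)+1)\,d$.
\end{lemma}

\begin{proof}
Let $q_0,q_1,\dots$ be one of the $2|J|$ paths. It is a shortest edge path, so Lemma \ref{lem:path} gives $|i-j|\leq C(1+d_S(q_i,q_j))$. Hence there is an integer $m\leq Cd$ such that $d_S(q_i,q_j)>2d+2$ whenever $|i-j|\geq m$.

To a point of $S\setminus X$, assign one of the paths and a vertex $q_i$ on it within distance $d/2+1$. Color the point by the path, the residue of $i$ modulo $m$, and the number of the piece containing it in the ball around $q_i$ (Lemma \ref{lem:ball}). Two points of the same color are at distance less than $d$ if they were assigned the same vertex, and at distance greater than $d$ otherwise.
\end{proof}

\noindent{\it A covering of the forest.}
We identify the vertices of $\F$ with the triangles of $\Hyp$. For each $x\in\tilde X$, choose equivariantly a nearest point $v_x\in\tilde\Net$ and a triangle $o(x)$ incident to $v_x$.

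\begin{lemma}\label{lem:cover}
There are a $\Gamma$-invariant family $\B$ of finite subtrees of $\F$ and a positive integer $h\leq Cd$ with the following properties.
\begin{enumerate}
\item[(i)] Every point of $\F$ lies in at least one and at most six members of $\B$.
\item[(ii)] For every $d$-pair $(x,y)$ in $\tilde X$, the vertices $o(x)$ and $o(y)$ lie in the same component of $\F$, and the segment between them is covered by at most $h$ members of $\B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Remove from the forest $\tilde P$ the vertices of $\tilde Q$ and their incident edges, and let $B$ be a component of what remains. As $Q$ spans a nonempty subtree of $P$, the finite tree $B$ is attached to the rest of $\tilde P$ by exactly one edge. Let $T_B$ be the subgraph of $\F$ induced by the triangles that have a vertex in $B$.

We check that $T_B$ is connected. The boundary of a thin neighborhood of $B$ is a loop which visits exactly these triangles. It only crosses edges with an endpoint in $B$. None of them is dual to a lift of an $e_i$ with $i\in J$, since those have both endpoints in $\tilde Q$. The loop crosses $\tilde P$ exactly once. Cutting it at this crossing gives a walk in $T_B$ through all of its vertices.

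Let $\B$ consist of the trees $T_B$ and the closed edges of $\F$. A triangle has three vertices and three sides, which gives (i).

If $(x,y)$ is a $d$-pair in $\tilde X$, every point of $[x,y]$ is within $d/2$ of an endpoint, and hence at distance more than $1$ from $\tilde Q$. So the edge path from $v_x$ to $v_y$ given by Lemma \ref{lem:path} avoids $\tilde Q$, and each of its vertices lies in some component $B$. The trees $T_B$ of two consecutive vertices meet, as both contain any triangle incident to the edge between these vertices. The union of these at most $Cd$ trees is therefore connected and contains $o(x)$ and $o(y)$. This gives (ii).
\end{proof}

\subsection{Degenerating to a tree}

The next lemma plays the part of Lemma \ref{lem:place}. We give the edges of $T$ length $1$, and write $\partial T$ for its set of ends. For $a,b\in T\cup\partial T$ we write $[a,b]$ for the segment, ray or line between them.

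\begin{lemma}\label{lem:tree}
There is a $\Lambda$-equivariant map $\pi:\Pone(\C)\to T\cup\partial T$ with the following property. If $z,w\in\Hyp$ are at distance $d$, then, after possibly exchanging $z$ and $w$, one of $\pi(z),\pi(\bar z)$ is a point of $T$ lying on $[\pi(w),\pi(\bar w)]$.
\end{lemma}

\begin{proof}
Let $\Omega_n=\C((\varepsilon^{1/n}))$, and let $\Omega=\bigcup_n\Omega_n$ be the field of Puiseux series. It is algebraically closed and has the cardinality of the continuum. Let $\X_n$ be the Bruhat--Tits tree of $\Omega_n$, with edges of length $1/n$. We use the following standard facts \cite[Chapter II, \S1]{Ser}.
\begin{itemize}
\item The group $\PGL_2(\Omega_n)$ acts on $\X_n$. The action is transitive on oriented edges, and their stabilizers are open.
\item The set of ends of $\X_n$ is equivariantly identified with $\Pone(\Omega_n)$.
\item Distinct points of $\Pone(\C)\subset\Pone(\Omega_n)$ lie in distinct directions from the base vertex. In particular all vertices have infinite degree.
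\end{itemize}
When $n$ divides $n'$, the tree $\X_n$ sits isometrically and equivariantly in $\X_{n'}$. The union $\X$ of these trees is a real tree. The group $\PGL_2(\Omega)$ acts on it by isometries, and the points of $\Pone(\Omega)$ are ends of it.

\smallskip
{\it Embedding $T$.}
Let $T_0\subset T$ be the finite tree formed by $G_0$ and the edges $e_i^\pm$ with $i\notin J$. Choose a simplicial embedding $j:T_0\to\X_1$. For $i\notin J$, the elements $\sigma_i\in\PGL_2(\Omega_1)$ that take the oriented edge $j(e_i^-)$ to $j(e_i^+)$ form a nonempty open set. This set contains all matrices
$$
\sigma_i=\begin{pmatrix}a_i'&b_i'\\c_i'&1\end{pmatrix}
$$
with $(a_i',b_i',c_i')$ in some product of three balls of $\Omega_1$. Balls are uncountable. So we can choose these entries one at a time in such a way that all of them together are algebraically independent over the countable field of constants $\Q(\tau)$.

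The assignment $\gamma_i\mapsto\sigma_i$ defines an action of the free group $\Lambda$ on $\X_1$. By the choice of the $\sigma_i$, the map $j$ extends to an equivariant simplicial map $T\to\X_1$. The star of each vertex of $T$ is a translate of a star contained in $T_0$, so this map is locally injective. It is therefore an isometric embedding, and we identify $T$ with its image.

\smallskip
{\it The map $\pi$.}
By \eqref{eq:indep}, there is an isomorphism between countable subfields of $\C$ and $\Omega$ which fixes $\tau$ and sends $a_i,b_i,c_i$ to $a_i',b_i',c_i'$ for $i\notin J$. Both $\C$ and $\Omega$ are algebraically closed, of transcendence degree the continuum over these subfields. So it extends to a field isomorphism $\iota:\C\to\Omega$. The induced map $\iota:\Pone(\C)\to\Pone(\Omega)$ is $\Lambda$-equivariant.

The subtree $T$ is closed in $\X$, so there is a nearest point retraction $\rho:\X\to T$. We extend it to ends. An end of $T$ is sent to itself, and any other end is sent to the point at which rays from $T$ towards it leave $T$. Set $\pi=\rho\circ\iota$.

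\smallskip
{\it The four points.}
Let $z,w$ be at distance $d$. By \eqref{eq:dist}, and because $\iota(\tau)=\tau$, some element of $\PGL_2(\Omega)$ takes
$$
\iota(w),\ \iota(\bar w),\ \iota(\bar z),\ \iota(z)\qquad\text{to}\qquad 0,\ \infty,\ 1,\ \tau^2.
$$
These are four distinct points of $\Pone(\C)$. Hence there is a point $m\in\X$ from which the four ends on the left lie in four distinct directions.

The degrees of $T$ are at most $3$, so at most three components of $\X\setminus\{m\}$ meet $T$. One of the four ends therefore belongs to a component that misses $T$, and $\rho$ sends this end to $\rho(m)\in T$. After exchanging $z$ and $w$ if necessary, it is $\iota(z)$ or $\iota(\bar z)$. Finally, $m$ lies on the line from $\iota(w)$ to $\iota(\bar w)$, so $\rho(m)\in[\pi(w),\pi(\bar w)]$.
\end{proof}

\subsection{Upper bounds}

\begin{proof}[Proof of Theorem \ref{thm:defect}]
By Lemma \ref{lem:removed}, it suffices to show that $\chi(X,d)\leq Cd^{75}$. This will follow from Proposition \ref{prop:lists} with $k=12$ and $\Delta=4h+12\leq Cd$.

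The group $\Gamma$ acts freely on $\B$, as the members of $\B$ are compact. So there is an equivariant map $\B\to\partial\Hyp$, and it is enough to construct the lists $M(x)\subset L(x)$ as subsets of $\B$.

Let $\tilde X_0$ be the set of $x\in\tilde X$ with $o(x)\in T$. Then $\tilde X$ is the disjoint union of the sets $\gamma\tilde X_0$ for $\gamma\in\Gamma/\Lambda$. By Lemma \ref{lem:cover}(ii), each $d$-pair in $\tilde X$ lies in one of them. So it is enough to construct $\Lambda$-equivariant lists on $\tilde X_0$.

Let $x\in\tilde X_0$ and $a\in\{\pi(x),\pi(\bar x)\}$. For $i\geq1$, let $R_i(x,a)$ be the longest initial segment of $[o(x),a]$ that can be covered by at most $i$ members of $\B$. It exists and is compact, because $\B$ is a locally finite covering by finite subtrees. We define the lists as follows.
\begin{itemize}
\item $M(x)$ consists of all members of $\B$ that contain the terminal point of $R_h(x,a)$, for either choice of $a$.
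\item $L(x)$ consists of $M(x)$ together with, for each choice of $a$, at most $2h$ members of $\B$ that cover $R_{2h}(x,a)$.
\end{itemize}
The coverings can be chosen equivariantly, since $\Lambda$ acts freely on $\tilde X_0$. By Lemma \ref{lem:cover}(i), $|M(x)|\leq12$ and $|L(x)|\leq4h+12$.

Let $(x,y)$ be a $d$-pair in $\tilde X_0$. By Lemma \ref{lem:tree}, after possibly exchanging $x$ and $y$, some $a\in\{\pi(x),\pi(\bar x)\}$ is a point of $T$ on $[\pi(y),\pi(\bar y)]$. Then $a\in[o(y),b]$ for some $b\in\{\pi(y),\pi(\bar y)\}$.

Let $q$ be the terminal point of $R_h(x,a)$, and let $m$ be the median of $o(x)$, $o(y)$ and $a$ in $T$. The segment $[o(x),m]$ is contained in $[o(x),o(y)]$, so it is covered by at most $h$ members of $\B$. Hence
$$
q\in[m,a]\subset[o(y),a]\subset[o(y),b].
$$
Moreover $[o(y),q]\subset[o(y),o(x)]\cup[o(x),q]$ is covered by at most $2h$ members of $\B$. Thus $q\in R_{2h}(y,b)$, and some member of $L(y)$ contains $q$. This member belongs to $M(x)$ by definition. So the hypothesis of Proposition \ref{prop:lists} holds, and
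$$
\chi(X,d)\leq(Cd^3)^{25}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
It suffices to show that $\delta(S)=0$ for almost every $S$. The lengths of finitely many closed geodesics define an injective real analytic map on Teichm\"uller space \cite[Theorem 10.7]{FM}. By the constant rank theorem, this map has rank $6g-6$ at some point. So there are length functions $\ell_1,\dots,\ell_{6g-6}$ such that the functions $\cosh\ell_i$ are local coordinates near that point.

A nonzero polynomial in the $\cosh\ell_i$ is then a nonzero real analytic function on a connected manifold, so its zero set has measure zero. There are countably many polynomials with rational coefficients. Outside the union of the zero sets of the nonzero ones, $\delta(S)=0$.
\end{proof}

\subsection{Random surfaces}

\begin{proof}[Proof of Corollary \ref{cor:random}]
Mirzakhani \cite[Theorem 4.10]{Mir} proved that, with probability tending to $1$, the diameter of $S$ is at most $40\log g$. For larger $d$ we have $\chi(S,d)=1$. So the upper bound follows from Theorem \ref{thm:B}.

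For the lower bound take $d=\frac16\log g$. By Monk's estimate \cite[Corollary 3]{Mon}, with probability tending to $1$, the proportion of the area of $S$ on which the injectivity radius is less than $d$ is at most $Cg^{-1/3}$. Lemma \ref{lem:meas} then gives
$$
\frac1{\chi_m(S,d)}\leq Cg^{-1/3}+\Bigl(1+\tfrac16\log g\Bigr)g^{-1/12},
$$
which is at most $g^{-1/13}$ for large $g$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABD} N.~Alon, M.~Buci\'c and J.~Davies, \emph{Hadwiger--Nelson problem for typical norms}, arXiv:2609.36220.

\bibitem{ABS} N.~Alon, M.~Buci\'c and L.~Sauermann, \emph{Unit and distinct distances in typical norms}, Geom. Funct. Anal. \textbf{35} (2025), 1--42.

\bibitem{AM} M.~F. Atiyah and I.~G. Macdonald, \emph{Introduction to commutative algebra}, Addison-Wesley, 1969.

\bibitem{Bea} A.~F. Beardon, \emph{The geometry of discrete groups}, Graduate Texts in Mathematics 91, Springer, 1983.

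\bibitem{BEHJ} N.~Bousquet, L.~Esperet, A.~Harutyunyan and R.~de Joannis de Verclos, \emph{Exact distance colouring in trees}, Combin. Probab. Comput. \textbf{28} (2019), 177--186.

\bibitem{dBE} N.~G. de Bruijn and P.~Erd\H os, \emph{A colour problem for infinite graphs and a problem in the theory of relations}, Indag. Math. \textbf{13} (1951), 371--373.

\bibitem{CS} M.~Culler and P.~B. Shalen, \emph{Varieties of group representations and splittings of $3$-manifolds}, Ann. of Math. \textbf{117} (1983), 109--146.

\bibitem{Dav} J.~Davies, \emph{Measurable obstructions for unmeasurable colourings}, arXiv:2610.12301.

\bibitem{Dew} S.~Dewar, \emph{Flexible placements of periodic graphs in the plane}, arXiv:1911.05634.

\bibitem{Epp} D.~Eppstein, \emph{Dynamic generators of topologically embedded graphs}, Proc. 14th ACM--SIAM Symposium on Discrete Algorithms (2003), 599--608.

\bibitem{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

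\bibitem{GGLS} M.~Gallet, G.~Grasegger, J.~Legersk\'y and J.~Schicho, \emph{On the existence of paradoxical motions of generically rigid graphs on the sphere}, arXiv:1908.00467.

\bibitem{Gol} K.~Golubev, \emph{On the support of a non-autocorrelated function on a hyperbolic surface}, arXiv:1908.11613.

\bibitem{GLS} G.~Grasegger, J.~Legersk\'y and J.~Schicho, \emph{Graphs with flexible labelings}, Discrete Comput. Geom. \textbf{62} (2019), 461--480.

\bibitem{Klo} B.~Kloeckner, \emph{Coloring distance graphs: a few answers and many questions}, Geombinatorics \textbf{24} (2015), 117--134.

\bibitem{KKV} M.~Koshelev, A.~Kupavskii and V.~Voronov, \emph{Ordinary and measurable colorings of Euclidean three-space}, arXiv:2610.18907.

\bibitem{Lin} N.~Linial, \emph{Locality in distributed graph algorithms}, SIAM J. Comput. \textbf{21} (1992), 193--201.

\bibitem{Mad} D.~A. Madore, \emph{The Hadwiger--Nelson problem over certain fields}, arXiv:1509.07023.

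\bibitem{Mir} M.~Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. \textbf{94} (2013), 267--300.

\bibitem{Mon} L.~Monk, \emph{Benjamini--Schramm convergence and spectrum of random hyperbolic surfaces of high genus}, arXiv:2002.00869.

\bibitem{OpenAI} OpenAI, \emph{The Euclidean plane is not five-colorable}, preprint, 2026, github.com/openai/math.

\bibitem{PP} H.~Parlier and C.~Petit, \emph{Chromatic numbers of hyperbolic surfaces}, Indiana Univ. Math. J. \textbf{65} (2016), 1401--1423; arXiv:1411.3565.

\bibitem{PP2} H.~Parlier and C.~Petit, \emph{Chromatic numbers for the hyperbolic plane and discrete analogs}, arXiv:1701.08648.

\bibitem{Ser} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{Sze} L.~A. Sz\'ekely, \emph{Measurable chromatic number of geometric graphs and sets without some distances in Euclidean space}, Combinatorica \textbf{4} (1984), 213--218.

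\bibitem{Woo} D.~R. Woodall, \emph{Distances realized by sets covering the plane}, J. Combin. Theory Ser. A \textbf{14} (1973), 187--200.

\end{thebibliography}

\end{document}
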